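\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\snc}{\mathrm{snc}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\dlog}{dlog}

\title[Type II degenerations of hyperk\"ahler manifolds]{The geometry of type II degenerations of hyperk\"ahler manifolds}
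\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Kulikov, the special fibre of a type II degeneration of K3 surfaces is a chain of elliptic ruled surfaces with a rational surface at each end. We extend this theorem to hyperk\"ahler manifolds of any dimension $2n$ and any deformation type. We show that the dual complex of a minimal dlt model is a unimodular triangulation of a lattice $n$-simplex. A stratum belonging to a $d$-dimensional face of the simplex is fibred in rationally connected varieties over an abelian variety isogenous to $E^d$, for one elliptic curve $E$. The main new tool is a Lefschetz theorem for local systems on the boundary of a Calabi--Yau pair.
\end{abstract}

\maketitle

\section{Introduction}

Degenerations of K3 surfaces fall into three types, according to whether the logarithm of the monodromy on $H^2$ has nilpotency index $1$, $2$ or $3$. Kulikov \cite{Kul77} and Persson--Pinkham \cite{PP81} showed that the type dictates the shape of the special fibre of a minimal semi-stable model. In type II the dual complex is an interval, the two end components are rational, and all other components are ruled over one elliptic curve.

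The same three types occur for hyperk\"ahler manifolds of dimension $2n$, and one would like to have Kulikov's description in this setting too. Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV18} settled type I. In the other two types they determined the dimension and the rational homology of the dual complex. Finer information has come from explicit constructions, such as the degenerations of Hilbert schemes studied by Gulbrandsen, Halle, Hulek and Zhang \cite{GHHZ21}. These start from a degenerating surface, and so do not reach the general polarized family even in the known deformation types. In this paper we prove the type II part of Kulikov's description for all hyperk\"ahler manifolds.

\subsection{The main results}

Let $0\in C$ be a smooth pointed complex curve. By a \emph{minimal dlt degeneration} we mean a flat projective morphism $f\colon X\to C$ with the following properties: $X$ is normal and $\QQ$-factorial, the fibres over $C\setminus\{0\}$ are hyperk\"ahler manifolds of dimension $2n$, the special fibre $X_0$ is reduced, $(X,X_0)$ is dlt, and $K_X\sim_{\QQ}0$ over $C$. Every smooth projective family of hyperk\"ahler manifolds over $C\setminus\{0\}$ has such a model after a finite base change; see \cite{Fuj11} and \cite[Section 1]{KLSV18}.

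The degeneration has \emph{type II} if the logarithm $N$ of the unipotent part of the monodromy on $H^2$ satisfies $N\neq0$ and $N^2=0$. In this case $\mathrm{Gr}^W_3H^2_{\lim}\cong H^1(E,\QQ)(-1)$ for an elliptic curve $E$. We write $\Sigma$ for the dual complex of $X_0$, and $Z_\tau$ for the stratum of $X_0$ attached to a cell $\tau$ of $\Sigma$.

\begin{theorem}\label{thm:A}
Let $X\to C$ be a minimal dlt degeneration of type II. Then $\Sigma$ is isomorphic to a regular unimodular triangulation of an $n$-dimensional lattice simplex $\Delta\subset\RR^n$.
\end{theorem}

Here \emph{regular} means that the maximal cells are the domains of linearity of a convex function. The embedding of $\Sigma$ in $\RR^n$ is read off from intersection numbers on $X$. Since $\Sigma$ is the essential skeleton of the generic fibre \cite[Theorem 3.3.3]{NX16}, this skeleton is PL homeomorphic to a closed $n$-ball.

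The faces of $\Delta$ carry more information than its topology. Our second result says that they govern the birational geometry of the strata.

\begin{theorem}\label{thm:B}
Let $\tau$ be a cell of $\Sigma$, and let $d$ be the dimension of the smallest face of $\Delta$ containing it. Then $\Alb(Z_\tau)$ is isogenous to $E^d$, and the Albanese morphism of $Z_\tau$ is surjective with rationally connected general fibre. In particular, exactly $n+1$ components of $X_0$ are rationally connected. The minimal strata are all isomorphic to one abelian variety, which is isogenous to $E^n$.
\end{theorem}

For $n=1$ these two theorems give Kulikov's chain. We make no assumption on the deformation type or on the second Betti number.

The proof starts from the residues of the symplectic form. They identify the tangent space of a maximal cell with the space of $1$-forms on its stratum, and this identification matches a natural integral affine structure across the cells of codimension one. Along cells of codimension two, the affine structure is convex by the Hodge--Riemann relations. The main difficulty is its holonomy. Simple connectedness of $\Sigma$ does not control this, since $\Sigma$ could be a flat orbifold with singular points. We therefore extend the holonomy representation to a local system on the complement of a subset of codimension three in $X_0$, where the simple connectedness of the general fibre forces it to be trivial. It follows that $\Sigma$ is a convex polytope. Finally, the equality $h^{2n-2}(\cO_{X_0})=1$ leaves room for only $n+1$ facets.

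The extension step rests on the following theorem, in which no symplectic form appears. Roughly, a local system is \emph{admissible} if it is unramified along every divisor of log discrepancy at most one; see Definition \ref{def:adm}.

\begin{theorem}\label{thm:C}
Let $(Z,B)$ be a projective dlt pair such that $B$ is reduced and $\QQ$-Cartier and $K_Z+B\sim0$. Assume that the dual complex of $B$ has dimension at least two, and that the centre of every divisor of log discrepancy one meets $B$. Then every admissible local system on $B$ extends to an admissible local system on $Z$.
\end{theorem}

\subsection{Related work}

The closest general result is \cite[Theorem 0.11 and Section 6]{KLSV18}, from which we use that $\dim\Sigma=n$. For the Hilbert schemes of a type II family of K3 surfaces, \cite{GHHZ21} identifies $\Sigma$ with the symmetric product of an interval. Brown and Mazzon \cite{BM19} showed that the essential skeleton is PL homeomorphic to a simplex for the Hilbert schemes and generalized Kummer varieties of a type II family of surfaces. Explicit degenerations of generalized Kummer varieties are studied in \cite{HHZ26} and \cite{KH26}, and type III degenerations of Hilbert schemes in \cite{ST25}. We do not treat type III here.

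Logarithmic symplectic forms on semi-stable degenerations and their residues were studied by Nagai \cite{Nag08} and Harder \cite{Har20}. For such models, Proposition \ref{prop:sigma} and Lemma \ref{lem:chamber} should be regarded as known. The affine structure across a wall is defined as in \cite{GHK15} and \cite{NXY19}. The idea of combining a birational model with positive boundary and a Lefschetz theorem is due to Koll\'ar and Xu \cite{KX16}, who applied it to covers of the dual complex. Theorem \ref{thm:C} deals with local systems that need not come from the dual complex, and controls their ramification on all birational models. This control is what allows an induction over the strata.

\subsection{Organization of the paper}

Section \ref{sec:CY} collects what we need about Calabi--Yau pairs. In Section \ref{sec:form} we extend the symplectic form over $X_0$ and study its residues. We use them in Section \ref{sec:small} to describe the strata of dimension at most $n+2$. Theorem \ref{thm:C} is proved in Section \ref{sec:lef}, Theorem \ref{thm:A} in Section \ref{sec:dual}, and Theorem \ref{thm:B} in Section \ref{sec:strata}. Section \ref{sec:hilb} compares the results with \cite{GHHZ21}.

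\subsection{Convention}

We work over $\CC$. Throughout, $X\to C$ is a minimal dlt degeneration of type II, and we shrink $C$ freely. Since $X_0$ is reduced, we may assume $K_X\sim0$. We write $X^{\snc}$ for the snc locus of $(X,X_0)$. For a projective variety $Z$ with rational singularities, $H^{p,0}(Z)$ is the space of holomorphic $p$-forms on a resolution; it is conjugate to $H^p(Z,\cO_Z)$. Local systems are local systems of lattices in the classical topology.

\section{Review of Calabi--Yau pairs}\label{sec:CY}

\subsection{Strata and birational models}

By a \emph{Calabi--Yau pair} we mean a projective dlt pair $(Z,B)$ with $B$ reduced and $K_Z+B\sim0$. We call a generator of $\omega_Z(B)$ a \emph{volume form}. The log discrepancy $a(R)\in\ZZ_{\geqslant0}$ of a divisor $R$ over $Z$ is the order of vanishing along $R$ of the volume form, viewed as a logarithmic form. We call $R$ \emph{crepant} if $a(R)\leqslant1$; this includes all prime divisors on $Z$. Since $K_Z+B$ is Cartier, $Z$ has canonical singularities outside $B$ and is smooth at every codimension two point lying on $B$.

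Let $S$ be a stratum of $B$ or of $X_0$, and let $\partial S$ be the union of its proper substrata. Then $(S,\partial S)$ is a Calabi--Yau pair whose volume form is a residue, and the dual complex $\cD(\partial S)$ is the link of the cell of $S$ \cite[Paragraph 15]{KX16}. For strata of $X_0$, the divisor $\partial S$ is $\QQ$-Cartier. The complexes $\Sigma$ and $\cD(B)$ are pure \cite[4.40]{Kol13}, and crepant birational pairs have PL homeomorphic dual complexes \cite[Theorem 13]{KX16}.

\begin{theorem}[Koll\'ar, Koll\'ar--Xu]\label{thm:KX}
Let $(Z,B)$ be a Calabi--Yau pair with $B\neq0$.
\begin{enumerate}[{\rm(i)}]
\item If $B$ is disconnected, then $(Z,B)$ is crepant birational to $Y\times(\PP^1,0+\infty)$ with $Y$ klt. In particular $B$ has exactly two components.
\item If $Z\dashrightarrow W$ is dominant and $W$ is not uniruled, then every stratum dominates $W$.
\item Let $B$ be $\QQ$-Cartier. There are a crepant birational projective lc pair $(\bar Z,\bar B)$ and a morphism $\bar q\colon\bar Z\to W$ such that $\bar B$ is the support of an effective $\bar q$-ample divisor, every lc centre dominates $W$, and $\bar Z\dashrightarrow Z$ restricts to a morphism $\bar Z\setminus\bar B\to Z\setminus B$.
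\end{enumerate}
\end{theorem}

These are Paragraph 16, Proposition 19 with Paragraph 18, and Theorem 49 of \cite{KX16}, the last applied to a small $\QQ$-factorialization. We need the following dlt version of (iii), which we call a \emph{Koll\'ar--Xu model}.

\begin{lemma}\label{lem:model}
In the situation of Theorem \ref{thm:KX}(iii), there is a $\QQ$-factorial Calabi--Yau pair $(Z_1,B_1)$, crepant birational to $(Z,B)$, with the following properties.
\begin{enumerate}[{\rm(i)}]
\item A crepant divisor whose centre is not contained in $B_1$ is a divisor on $Z_1$.
\item The map $Z_1\dashrightarrow Z$ restricts to a morphism $Z_1\setminus B_1\to Z\setminus B$.
\item There is a log resolution $p\colon\tilde Z\to Z$ such that, if $\Theta\subset\tilde Z$ is the sum of the divisors with $a=0$, the pairs $(\tilde Z,\Theta)$ and $(Z_1,B_1)$ agree near the generic points of all their strata.
\item There is a morphism $q\colon Z_1\to W$ with connected fibres such that every stratum dominates $W$.
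\item There is a generically finite morphism $Z_1\to\PP^M$ under which $B_1$ is the preimage of a linear subspace of codimension at most $\dim W+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the proof of \cite[Lemma 11]{KX16}. Let $\tilde Z$ be a common log resolution of $Z$ and $\bar Z$. Let $\Xi$ be the sum of the divisors on $\tilde Z$ which have $a\geqslant2$, or have $a=1$ and map into $\bar B$. They are exceptional over $\bar Z$, and $K_{\tilde Z}+\Theta+\frac12\Xi$ is $\QQ$-linearly equivalent to an effective divisor with support $\Xi$. The corresponding MMP over $\bar Z$ contracts exactly $\Xi$ and is an isomorphism at the generic points of the lc centres. Let $(Z_1,B_1)$ be its outcome. Then $B_1$ is the preimage of $\bar B$, and (ii)--(iv) follow after a Stein factorization. Part (i) holds because a crepant divisor over the canonical variety $\bar Z\setminus\bar B$ appears on every resolution.

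For (v), choose a very ample divisor $H$ on $W$ and an effective Cartier divisor $D=\{s=0\}$ with support $\bar B$ such that $D+\bar q^*H$ is very ample. Take $\dim W+1$ sections $h_i$ of $H$ without common zero. The sections $sh_i$ cut out $\bar B$.
\end{proof}

\subsection{Holomorphic forms and the snc locus}

\begin{lemma}\label{lem:forms}
Let $(Z,B)$ be a Calabi--Yau pair of dimension $d$ with $B\neq0$.
\begin{enumerate}[{\rm(i)}]
\item For every stratum $S$, the restriction $H^{p,0}(Z)\to H^{p,0}(S)$ is injective.
\item For $V=B$ or $V=X_0$ there is a spectral sequence, degenerating at $E_2$,
\[
E_1^{a,b}=\bigoplus_{\dim\tau=a}H^b(Z_\tau,\cO)\Longrightarrow H^{a+b}(V,\cO_V),
\]
where $Z_\tau$ runs over the strata of $V$.
\item If $B$ is connected, then $H^{d-1,0}(Z)=0$.
\item If $H^{d-2,0}(Z)=0$, then $H^1(Z,\cO)\to H^1(B,\cO)$ is surjective and $\cD(B)$ is not a circle.
\end{enumerate}
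\end{lemma}

\begin{proof}
Holomorphic forms are pulled back from the base of the maximal rationally connected (MRC) fibration, which is not uniruled. So (i) follows from Theorem \ref{thm:KX}(ii).

The scheme $V$ is Du Bois \cite{KK10} and its strata have rational singularities. Applying $\mathrm{Gr}^0_F$ to the Mayer--Vietoris spectral sequence therefore gives the sequence in (ii). It degenerates because $E_1^{a,b}$ has weight $b$.

For the rest we use Serre duality and $0\to\omega_Z\to\cO_Z\to\cO_B\to0$. By (i), $H^1(\cO_Z)$ injects into $H^1(\cO_D)$ for each component $D$ of $B$. If $B$ is connected, it follows that $H^1(\omega_Z)=0$, which is (iii). In (iv) we have $H^2(\omega_Z)=0$, which gives the surjectivity. The subspace $H^1(\cD(B),\CC)\subset H^1(\cO_B)$ restricts to zero on every component, so it must then vanish.
\end{proof}

\begin{lemma}\label{lem:snc}
For every stratum $Z$ of $X_0$, the set $Z\setminus X^{\snc}$ has codimension at least two in $Z$.
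\end{lemma}

\begin{proof}
Let $x$ be a codimension one point of $Z$. We may assume that $x\notin\partial Z$. Choose a chain $X=V_0\supset V_1\supset\dots\supset V_{r+1}=Z$ of strata, each a divisor in the previous one. Then $Z$ is regular at $x$. It suffices to show, by descending induction, that if $V=V_{i+1}$ is regular at $x$ then it is Cartier in $V_i$ at $x$.

The divisor $V$ is $\QQ$-Cartier, so $\cO(-V)$ and $\cO(-2V)$ are Cohen--Macaulay \cite[5.25]{KM98}. Their quotient is a maximal Cohen--Macaulay module of rank one on $V$, hence is free at $x$. A lift of a generator has divisor $V+V'$, where $V'$ is effective and $\QQ$-Cartier. Since $V_i$ is smooth at the codimension one points of $V$, the intersection $V'\cap V$ contains no divisor of $V$ near $x$. Therefore $x\notin V'$.
\end{proof}

\section{The symplectic form}\label{sec:form}

\subsection{Residues}

Let $\tau$ be a cell of dimension $r$ and codimension $k=n-r$. Its stratum $Z=Z_\tau$ has dimension $n+k$ and lies on components $D_0,\dots,D_r$ of $X_0$. The tangent lattice of $\tau$ is
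\[
T_\tau=\Big\{\textstyle\sum\nu_ie_i\in\ZZ^{r+1}\ \Big|\ \sum\nu_i=0\Big\}.
\]
If $z_i$ is a local equation of $D_i$, sending $\nu$ to $\sum\nu_iz_i\partial_{z_i}$ gives a canonical exact sequence on $Z\cap X^{\snc}$,
\begin{equation}\label{eq:tangent}
0\to T_\tau\otimes\cO_Z\to\cT_{X/C}(-\log X_0)|_Z\to\cT_Z(-\log\partial Z)\to0 .
\end{equation}

\begin{proposition}\label{prop:sigma}
The sheaf $\Omega^2_{X/C}(\log X_0)$ has a nowhere degenerate section $\sigma$ on $X^{\snc}$ such that the following holds for every $\tau$.
\begin{enumerate}[{\rm(i)}]
\item The lattice $T_\tau$ is isotropic for $\sigma$. For $\nu\in T_\tau$, the contraction $\rho_\tau(\nu)=\iota_\nu\sigma$ belongs to $H^{1,0}(Z)$.
\item The map $\rho_\tau\colon T_\tau\otimes\CC\to H^{1,0}(Z)$ is the $(1,0)$-part of an injective morphism of Hodge structures $H^1(E,\QQ)^{\oplus r}\to H^1(Z,\QQ)$.
\item Put $\rho_i=\rho_\tau(e_i-e_0)$. Then $\eta_j=\rho_1\wedge\dots\wedge\rho_r\wedge\sigma^j$ is a rational form on $Z$ with at most a logarithmic pole along every divisor over $Z$. The form $\eta_k$ is a volume form.
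\end{enumerate}
\end{proposition}

\begin{proof}
Take a log resolution of $(X,X_0)$ which is an isomorphism over $X^{\snc}$. A base change $t=s^m$ and a toroidal modification give a semi-stable model $f'\colon X'\to C'$ \cite{KKMS73}. By \cite{Ste76}, $f'_*\Omega^p_{X'/C'}(\log X'_0)$ is the Hodge bundle $F^p$ in the canonical extension of $H^p$. Let $\sigma'$ be a generator for $p=2$. The map $\mathrm{Sym}^nH^2\to H^{2n}$ is injective \cite{Ver96}, hence is a split morphism of polarizable variations. So $\sigma'^n$ is a generator for $p=2n$. The pullback of a generator of $K_{X/C}$ is another one, because $(X,X_0)$ is lc.

It follows that $\sigma'$ is regular and nondegenerate at the generic points of the components coming from $X_0$. Up to a unit on $C'$, it equals $s^a$ times the pullback of a relative form on $X\setminus X_0$. Comparing orders along one of these components shows that $m$ divides $a$. So we may take $\sigma'$ to be the pullback of a form $\sigma$. Then $\sigma$ is regular and nondegenerate in codimension one, hence on all of $X^{\snc}$.

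Choose an $r$-dimensional cell of the dual complex of $X'_0$ inside $\tau$. Its stratum is smooth, projective and birational to $Z$, and the sequences \eqref{eq:tangent} agree generically. We can thus check the assertions on $X'$. In the weight spectral sequence of \cite{Ste76}, the double residue embeds $\mathrm{Gr}^W_4H^2_{\lim}$ in $H^0$ of the triple loci, and the single residue embeds $\mathrm{Gr}^W_3H^2_{\lim}$ in $H^1(-1)$ of the double loci. In type II the first group is zero. Hence the double residues of $\sigma'$ vanish, and its single residues are holomorphic $1$-forms. They are the images of a generator of $H^{1,0}(E)$ under morphisms of rational Hodge structures. The $\rho_i$ are restrictions of these forms, and they are independent since $\sigma$ is nondegenerate. This proves (i) and (ii).

By (i), contraction with $T_\tau$ kills $\eta_j$. So $\eta_j$ is a logarithmic form on the stratum of $X'_0$, and hence on every birational model. Finally, $\eta_k$ is a nonzero multiple of the residue of $\sigma^n$.
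\end{proof}

The maps $\rho_\tau$ are compatible with restriction to substrata. Near a point of $Z\setminus\partial Z$, let $f_i$ be an equation of a Cartier multiple $mD_i$. Then
\begin{equation}\label{eq:split}
\sigma|_Z=\frac1m\sum_{i=1}^r\dlog f_i\wedge\rho_i+\sigma_0,
\end{equation}
where contraction with $T_\tau$ kills $\sigma_0$. By Lemma \ref{lem:snc}, $\sigma_0$ is a reflexive $2$-form on an open subset of $Z$. Reflexive forms on klt varieties are regular on resolutions \cite[Theorem 1.4]{GKKP11}. In particular $\eta_j=\rho_1\wedge\dots\wedge\rho_r\wedge\sigma_0^j$ is regular on every resolution of $Z\setminus\partial Z$.

\subsection{Crepant divisors meet the boundary}

\begin{proposition}\label{prop:compact}
Assume that $k\geqslant2$ and $H^{n+k-2,0}(Z)=0$. Then the centre of every crepant divisor over $Z$ meets $\partial Z$. The assumption holds whenever $k\geqslant3$.
\end{proposition}

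\begin{proof}
The last assertion follows from Lemma \ref{lem:forms}(i), as the minimal strata have dimension $n$.

Let $\tilde Z\to Z$ be the functorial log resolution, and let $U$ be the preimage of $Z\setminus\partial Z$. A crepant divisor whose centre misses $\partial Z$ appears as a smooth projective divisor $R\subset U$. At a general point of $R$ the volume form $\eta_k$ does not vanish. There the $\rho_i$ are independent, and $\sigma_0$ is nondegenerate on their common kernel $\mathcal F$, which has rank $2k$.

We claim that $\mathcal F$ is not tangent to $R$. By Proposition \ref{prop:sigma}(ii), the $\rho_i$ come from a morphism $\alpha$ from $\tilde Z$ to an abelian variety of dimension $r$. Locally on $Z\setminus\partial Z$, define vector fields $\xi_i$ by
\[
\iota_{\xi_i}\eta_k=(-1)^{i-1}\rho_1\wedge\dots\wedge\widehat{\rho_i}\wedge\dots\wedge\rho_r\wedge\sigma_0^k .
\]
They satisfy $\rho_j(\xi_i)=\delta_{ij}$, and they lift to $U$ by \cite[Corollary 4.7]{GKK10}. Hence $\alpha|_U$ is smooth. If $\mathcal F$ were tangent to $R$, then $R$ would contain a connected component of a fibre of $\alpha|_U$. Being compact, this would be a connected component of a fibre of $\alpha$. Then $\partial Z$ would not dominate the Stein factorization of $\alpha$, contrary to Theorem \ref{thm:KX}(ii).

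By the claim, $\eta_{k-1}$ restricts to a nonzero holomorphic form of degree $n+k-2$ on $R$. This form is logarithmic at infinity, so it defines a cohomology class on $U$. The groups $H^*(U)$ and $H^*(\tilde Z)$ have the same image in $H^*(R)$ \cite[3.2.18]{Del71}. Therefore $H^{n+k-2,0}(\tilde Z)\neq0$, a contradiction.
\end{proof}

\section{The strata of small dimension}\label{sec:small}

We call the cells of codimension $0$, $1$ and $2$ \emph{chambers}, \emph{walls} and \emph{ridges}. By Theorem \ref{thm:KX}(i), a wall lies in either two chambers or one. We call it \emph{interior} or \emph{exterior} accordingly. By the same result, the link of a cell of codimension at least two is connected. Hence any two chambers are joined by a chain of chambers crossing interior walls. If both contain a cell $\tau$, the chain can be chosen in the star of $\tau$.

\subsection{Chambers}

\begin{lemma}\label{lem:chamber}
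Let $\tau$ be a chamber. Then $A=Z_\tau$ is an abelian variety isogenous to $E^n$, and $\rho_\tau\colon T_\tau\otimes\CC\to H^{1,0}(A)$ is an isomorphism.
\end{lemma}

\begin{proof}
The variety $A$ has canonical singularities and $\rho_1\wedge\dots\wedge\rho_n$ generates $K_A$. Its Albanese morphism is surjective with connected fibres \cite[Theorem 1]{Kaw81}, and is unramified on the smooth locus. It is thus a birational morphism onto a smooth variety which contracts no divisor, hence an isomorphism. Now apply Proposition \ref{prop:sigma}(ii).
\end{proof}

\subsection{Walls}\label{ssec:walls}

Let $\tau$ be an interior wall with vertices $v_1,\dots,v_n$. Let $\tau_0$ and $\tau_\infty$ be the adjacent chambers, with extra vertices $v_0$ and $v_\infty$, and let $D_i$ be the component of $X_0$ belonging to $v_i$. By Theorem \ref{thm:KX}(i), the Albanese morphism of $Z_\tau$ induces isomorphisms
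\begin{equation}\label{eq:link}
Z_{\tau_0}\cong\Alb(Z_\tau)\cong Z_{\tau_\infty},
\end{equation}
and its general fibre $\Gamma$ is a smooth rational curve. By Lemma \ref{lem:snc} we have $\Gamma\subset X^{\snc}$. All computations below take place near $\Gamma$, where we regard $D_0$ and $D_\infty$ as distinct divisors. They meet $\Gamma$ transversally at the points $0$ and $\infty$.

Since $X_0\cdot\Gamma=0$, we can place $\tau_0$ and $\tau_\infty$ in $\RR^n$ as unimodular simplices, on opposite sides of $\tau$, subject to the affine relation
\begin{equation}\label{eq:wall}
v_0+v_\infty+\sum_{i=1}^n(D_i\cdot\Gamma)\,v_i=0 .
\end{equation}
This defines an integral affine structure on $\tau_0\cup\tau_\infty$. A piecewise affine function $h$ is affine for it exactly when $\sum h(v_i)D_i$ has degree zero on $\Gamma$.

\begin{lemma}\label{lem:interior}
Identify $T_{\tau_0}$ with $T_{\tau_\infty}$ by \eqref{eq:wall}, and $Z_{\tau_0}$ with $Z_{\tau_\infty}$ by \eqref{eq:link}. Then $\rho_{\tau_0}=\rho_{\tau_\infty}$.
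\end{lemma}

\begin{proof}
The two maps agree on $T_\tau$. The bundle $\cT_{X/C}(-\log X_0)|_\Gamma$ is a successive extension of $T_\tau\otimes\cO$, of $\cT_\Gamma(-0-\infty)$ and of the pullback of $\cT_{\Alb}$. So it is trivial, and $\sigma$ is constant on pairs of global sections. Let $z$ be a coordinate on $\Gamma$, and let $\xi$ be a global section lifting $z\partial_z$. Then $\xi(0)\in T_{\tau_0}\otimes\CC$ is transversal to $\tau$, we have $\xi(\infty)\in T_{\tau_\infty}\otimes\CC$, and $\rho_{\tau_0}(\xi(0))=\rho_{\tau_\infty}(\xi(\infty))$.

It remains to compare these two vectors. The bundle $\cO(-D_i)|_\Gamma$ has generators $x_i$ on $\Gamma\setminus\infty$ and $x_i'$ on $\Gamma\setminus0$ with $x_i=z^{D_i\cdot\Gamma}x_i'$. The regular functions $\dlog x_i(\xi)$ and $\dlog x'_i(\xi)$ differ by $D_i\cdot\Gamma$, so both are constant. Thus $\xi(0)-\xi(\infty)=\sum_i(D_i\cdot\Gamma)e_i$, with the sum over all $n+2$ vertices. This is the relation \eqref{eq:wall}.
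\end{proof}

\begin{lemma}\label{lem:exterior}
Let $\tau$ be an exterior wall, $D=Z_\tau$ and $A=\partial D$.
\begin{enumerate}[{\rm(i)}]
\item We have $H^{p,0}(D)=\bigwedge^pT_\tau\otimes\CC$ for all $p$. In particular $H^{n,0}(D)=0$.
\item The Albanese morphism of $D$ is surjective with connected fibres. The fibres of $A\to\Alb(D)$ consist of one or two elliptic curves. In the first case the general Albanese fibre of $D$ is a rational surface.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:forms}, $H^{*,0}(D)$ is a subalgebra of the exterior algebra $H^{*,0}(A)$, and it vanishes in degree $n$. It contains the hyperplane $T_\tau\otimes\CC$ in degree one. A $p$-form outside $\bigwedge^pT_\tau\otimes\CC$ has nonzero product with some element of $\bigwedge^{n-p}T_\tau$, so (i) follows.

The map $A\to\Alb(D)$ is then a surjection of abelian varieties. The Stein factorization of $D\to\Alb(D)$ is dominated by that of $A\to\Alb(D)$. It is thus an abelian variety, and so equals $\Alb(D)$. A general fibre $S$ gives a Calabi--Yau pair $(S,S\cap A)$ of dimension two, whose boundary has at most two connected components. If it has one, then $H^{1,0}(S)=0$ by Lemma \ref{lem:forms}(iii). As $S$ has negative Kodaira dimension, it is rational.
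\end{proof}

We call $\tau$ \emph{twisted} in the second case of (ii). The Stein factorization of $A\to\Alb(D)$ then gives an \'etale double cover $A^\sharp\to\Alb(D)$. Twisted walls will be excluded in Section \ref{sec:strata}.

\subsection{Ridges}

Let $\tau$ be a ridge and $Z=Z_\tau$. Its link is an interval or a circle. Let $D_0,D_1,\dots$ be the consecutive components of $\partial Z$. When $D_i$ belongs to an interior wall, let $\Gamma_i\subset D_i$ be the rational curve considered above. Unfolding successive chambers and dividing by $T_\tau$, we obtain vectors $w_i\in\ZZ^2$ with
\begin{equation}\label{eq:fan}
\det(w_{i-1},w_i)=1,\qquad w_{i-1}+w_{i+1}+(D_i\cdot\Gamma_i)\,w_i=0 .
\end{equation}

\begin{lemma}\label{lem:interval}
Suppose that the link is an interval, with components $D_0,\dots,D_l$. Then $H^{n,0}(Z)=0$, and the total angle from $w_0$ to $w_l$ is at most $\pi$.
\end{lemma}

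\begin{proof}
The space $H^{n,0}(Z)$ injects into $H^{n,0}(D_0)=0$. We pass to a log resolution which is an isomorphism over the snc locus. For $0<i<l$, choose nonzero forms $\omega_i\in H^{n,0}(D_i)$ which agree on the minimal strata. Let $\gamma_i\in H^{n+1,1}$ be their Gysin images. Integrating along the Albanese fibres of $D_j$ gives
\[
(\sqrt{-1})^{n^2}\int\gamma_i\wedge\bar\gamma_j=c\,(D_i\cdot\Gamma_j),
\]
where $c>0$ is the common volume of the minimal strata. Since $H^{n,0}(Z)=0$, all of $H^{n+1,1}$ is primitive. By the Hodge--Riemann relations, the matrix $(D_i\cdot\Gamma_j)_{0<i,j<l}$ is negative semi-definite.

Suppose that the total angle exceeds $\pi$. Then it contains in its interior an arc of length $\pi$ whose ends avoid the $w_i$. Let $w_a,\dots,w_b$ be the vectors in this arc, so that $0<a\leqslant b<l$. Let $\lambda$ be a linear function which is positive on the open arc. It is negative on $w_{a-1}$ and $w_{b+1}$, and \eqref{eq:fan} gives
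\[
\sum_{i,j=a}^b\lambda(w_i)\lambda(w_j)(D_i\cdot\Gamma_j)=-\lambda(w_{a-1})\lambda(w_a)-\lambda(w_b)\lambda(w_{b+1})>0 .
\]
This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:toric}
Let $(Z_1,B_1)$ be either $(Z,\partial Z)$ or a Koll\'ar--Xu model of it. Let $q\colon Z_1\dashrightarrow W$ be an almost holomorphic map with connected fibres, where $\dim W=n$ and every stratum dominates $W$. Let $(F,B_F)$ be a general fibre.
\begin{enumerate}[{\rm(i)}]
\item The surface $F$ is smooth and toric, with toric boundary $B_F$.
\item Let $G$ be the monodromy group of the dual graph of $B_F$, which is a cycle. For every minimal stratum $A$, the map $A\dashrightarrow W$ is generically Galois with group $G$.
\item In the induced $G$-cover $Z'\to Z_1$, the inertia group of a crepant divisor is trivial or is generated by a reflection of the cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
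(i) The minimal strata have dimension $n$, so $B_F$ has nodes. By connectedness and adjunction it is a cycle of rational curves, and $F$ is rational. The singularities of $F$ are Du Val points away from $B_F$. We resolve them crepantly over an open subset of $W$. The forms $\eta_j$ are then regular outside $B_1$ and logarithmic along $B_1$. The double residues of $\eta_1$ vanish: this holds on $Z$ by Proposition \ref{prop:sigma}(i), and is preserved by pullback.

The forms $\rho_1,\dots,\rho_{n-2}$ come from $W$. Complete them by $\varphi_1,\varphi_2$ to a local coframe on $W$. Let $Q$ be the quotient of $\Omega^1_{Z_1}(\log B_1)|_F$ by the $\rho_i$, so that
\[
0\to\cO\varphi_1\oplus\cO\varphi_2\to Q\to\Omega^1_F(\log B_F)\to0 .
\]
Along $F$ we have $\eta_1=\rho_1\wedge\dots\wedge\rho_{n-2}\wedge\bar\sigma$ for a section $\bar\sigma$ of $\bigwedge^2Q$. Its image in $\Omega^2_F(\log B_F)\cong\cO_F$ vanishes at the nodes, hence everywhere. Thus $\bar\sigma\equiv\varphi_1\wedge\theta_1+\varphi_2\wedge\theta_2$ modulo $\varphi_1\wedge\varphi_2$, with $\theta_1,\theta_2\in H^0(\Omega^1_F(\log B_F))$. Since $\eta_2\neq0$, the form $\theta_1\wedge\theta_2$ is nonzero, and so vanishes nowhere. Therefore $\Omega^1_F(\log B_F)$ is trivial and $F\setminus B_F$ has Euler number zero. An anticanonical pair with this property is toric \cite[Lemma 2.7]{Fri15}. In particular there were no Du Val points.

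(ii) The two branches at a node lie on different components of $B_1$. So $G$ acts freely on the nodes, and each minimal stratum corresponds to one orbit.

(iii) We replace $A$ by the abelian variety birational to it, on which $G$ acts faithfully. The generic fibre of $Z'\dashrightarrow A$ is a toric surface whose boundary curves are defined over $\CC(A)$. Let $x,y\in\CC(Z')$ be torus coordinates on it. The volume form pulls back to
\[
\Omega=\omega_A\wedge\dlog x\wedge\dlog y,
\]
where $\omega_A$ is a rational form on $A$. Taking the residue along the tautological node shows that $\omega_A$ is a volume form of $A$.

Inertia groups are cyclic. Suppose that the inertia group of a divisor $R'$ over a crepant divisor $R$ is generated by a rotation $g$ of order $e>1$. Then $g$ acts on the character lattice of the torus by a nontrivial matrix of determinant one, and so it preserves $\omega_A$. It fixes the centre of $R'$ on $A$ pointwise. At a general point of this centre, choose linear eigencoordinates $u_1,\dots,u_n$ on $A$, with $u_1,\dots,u_j$ the non-invariant ones. The product $u_1\cdots u_j$ is invariant and vanishes along $R'$, so it vanishes to order at least $e$. Up to a constant, $\Omega/(u_1\cdots u_j)$ is the wedge product of the logarithmic forms
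\begin{equation}\label{eq:coframe}
\dlog u_1,\dots,\dlog u_j,\ du_{j+1},\dots,du_n,\ \dlog x,\ \dlog y .
\end{equation}
As a logarithmic form, $\Omega$ vanishes along $R'$ to order $e\,a(R)\leqslant e$. Hence \eqref{eq:coframe} is a basis of the logarithmic cotangent space at a general point of $R'$. The inertia group acts trivially on this space. But modulo the first $n$ forms, $g$ acts on $\dlog x,\dlog y$ by the nontrivial matrix above. This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:circle}
Suppose that the link of $\tau$ is a circle. Then Lemma \ref{lem:toric} applies to the MRC fibration of $Z$, and $Z'\to Z$ is unramified along all crepant divisors. The fan of $F$ is obtained from \eqref{eq:fan} by going $|G|$ times around the link.
\end{corollary}

\begin{proof}
The MRC fibration $Z\dashrightarrow W$ of a dlt pair is almost holomorphic \cite{HM07}. We have $\dim W\geqslant n$ by Lemma \ref{lem:forms}(iv), and $\dim W\leqslant n$ by Theorem \ref{thm:KX}(ii). The link is the quotient of the cycle by $G$, so $G$ consists of rotations. The components of $B_F$ are rational curves, hence are Albanese fibres $\Gamma_i\subset D_i$. Their self-intersection numbers on $F$ are $D_i\cdot\Gamma_i$.
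\end{proof}

\section{A Lefschetz theorem for local systems}\label{sec:lef}

\subsection{Admissible local systems}

\begin{definition}\label{def:adm}
Let $(Z,B)$ be a Calabi--Yau pair. A local system on a dense Zariski open subset of $Z$ is \emph{admissible} if its local monodromy around every crepant divisor is trivial.

Let $V=B$ or $V=X_0$. An \emph{admissible local system on $V$} is a local system on a Zariski open subset containing the generic points of all strata, whose restriction to each component $(D,\partial D)$ is admissible. In both cases we allow the open subset to be shrunk.
\end{definition}

Admissibility on $Z$ is invariant under crepant birational maps. An admissible local system extends to the smooth locus of $Z$, so it can be restricted to an open subset of $B$ containing the generic points of all strata.

\begin{lemma}\label{lem:codim3}
An admissible local system on $V$ extends to $V\setminus Y$, where $Y$ is closed, has codimension at least three in $V$, and contains no stratum.
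\end{lemma}

\begin{proof}
On a component $D$, the local system extends to the smooth locus. In codimension two, $D$ has only Du Val singularities, and they lie outside $\partial D$. Their minimal resolution is crepant and has simply connected fibres, so the local system extends over them too. Let $Y$ be the union of the remaining singular loci of the components. The intersections of components are disjoint unions of normal varieties. Hence the gluing isomorphisms and the cocycle condition extend from their generic points to the complement of $Y$.
\end{proof}

\begin{proposition}\label{prop:trivial}
Every admissible local system on $X_0$ is constant.
\end{proposition}

\begin{proof}
Let $S\subset X$ be the intersection of $2n-2$ general relatively very ample divisors, over a small disc around $0$. Then $S$ is normal and retracts onto $S_0$, which is reduced and disjoint from $Y$. The smooth fibres of $S$ are simply connected by the Lefschetz theorem. Thus $\pi_1(S\setminus S_0)$ is generated by a loop on a local section through a smooth point of $S_0$. This group surjects onto $\pi_1(S)$, so $\pi_1(S_0)=\pi_1(S)=1$.

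The local system is therefore constant on $S_0$. For each component $D$, the map $\pi_1(D_{\mathrm{reg}}\cap S_0)\to\pi_1(D_{\mathrm{reg}})$ is surjective. So a section over $S_0$ extends to every $D\setminus Y$. These extensions agree, because $S_0$ meets every component of the double locus.
\end{proof}

\subsection{Germs along a divisor}

Let $U$ be a Zariski open subset of a variety $V$, and let $T\subset V$ be a subset. By a \emph{germ along $T$} we mean a local system on the intersection of $U$ with an arbitrarily small classical neighbourhood of $T$. Germs can be glued along open covers of $T$.

We use two Lefschetz theorems from \cite[II.1.2 and II.1.3]{GM88}. Let $U$ be a smooth, not necessarily compact, algebraic variety of dimension $d$. The subscript $\delta$ denotes a sufficiently small neighbourhood.
\begin{itemize}
\item If $\mu\colon U\to\PP^M$ is quasi-finite and $L$ is any linear subspace of codimension $c$, then the pair $(U,\mu^{-1}(L_\delta))$ is $(d-c)$-connected.
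\item Let $U\subset\CC^M$ be locally closed, let $S$ be a small sphere around a point of its closure, and let $H$ be any hyperplane through that point. Then $(U\cap S,\,U\cap S\cap H_\delta)$ is $(d-2)$-connected.
\end{itemize}

\begin{lemma}\label{lem:germs}
Let $V$ be a normal projective variety and $\mu\colon V\to\PP^M$ a morphism which is quasi-finite on a smooth dense open subset $U$. Let $D$ be the support of an effective Cartier divisor, and assume that $D=\mu^{-1}(L)$ for a linear subspace $L$ of codimension at most $\dim V-2$. Let $Y\subset D$ be closed of codimension at least four in $V$. Then restriction is an equivalence from local systems on $U$ to germs along $D\setminus Y$.
\end{lemma}

\begin{proof}
By the first theorem above, local systems on $U$ are equivalent to germs along $D$. Choose a Whitney stratification of $V$ in which $U$, $D$ and $Y$ are unions of strata, and remove the strata of $Y$ one at a time. Near a point of such a stratum, $V$ is the product of a ball and the cone over the link $\Lambda$ of a normal slice. Germs along $D$ are locally the same as local systems on $U\cap\Lambda$. After removing the stratum, they are local systems on the part of $U\cap\Lambda$ near $D$. Embed the slice so that an equation of $D$ is one of the coordinates. The slice has dimension at least four, so the two categories are equivalent by the second theorem.
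\end{proof}

\subsection{The extension theorem}

If $\dim\cD(B)\geqslant2$, then some stratum has codimension at least three, so a Koll\'ar--Xu model has $\dim Z-\dim W\geqslant3$. Thus Theorem \ref{thm:C} is contained in the following statement.

\begin{theorem}\label{thm:extension}
Let $(Z,B)$ be a Calabi--Yau pair with $B$ $\QQ$-Cartier, such that the centre of every crepant divisor meets $B$. Assume that it has a Koll\'ar--Xu model with $\dim Z-\dim W\geqslant3$. Then every admissible local system $\cM$ on $B$ is the restriction of an admissible local system on $Z$.
\end{theorem}

\begin{proof}
We use the notation of Lemma \ref{lem:model}.

\textsc{Step 1.} We transfer $\cM$ to $B_1$. Each stratum of $\Theta$ maps onto a stratum of $B$. So $p^*\cM$ defines a local system $\cM_1$ near the generic points of the strata of $B_1$. We claim that it is admissible.

Let $D$ be a component of $\Theta$ and $S=p(D)$. The valuation of $D$ is monomial at the generic point of $S$. Hence $D$ is birational to $S\times\mathbb G_m^j$, with volume form $\omega_S\wedge\dlog y_1\wedge\dots\wedge\dlog y_j$. Let $R$ be a crepant divisor over $D$. If its valuation is trivial on $\CC(S)$, then $p^*\cM$ is unramified along it. Otherwise the valuation restricts to $c\cdot\mathrm{ord}_{R_0}$, for a divisor $R_0$ over $S$ and an integer $c\geqslant1$. The shape of the volume form gives $a(R)\geqslant c\,a(R_0)$. So $R_0$ is crepant, which proves the claim.

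\textsc{Step 2.} We construct the extension. By Lemma \ref{lem:codim3}, $\cM_1$ is defined on $B_1\setminus Y$, where $Y$ has codimension at least four in $Z_1$. It extends to a classical neighbourhood of $B_1\setminus Y$, uniquely as a germ. By Lemmas \ref{lem:model}(v) and \ref{lem:germs}, there is a local system $\cL$ on a dense open subset $U\subset Z_1$ with the same germ along $B_1\setminus Y$. In particular, $\cL$ is constant near each point of $B_1\setminus Y$.

A prime divisor on $Z_1$ meets $B_1$, by Lemma \ref{lem:model}(ii) and our hypothesis. The intersection has codimension at most two, so it is not contained in $Y$. Hence $\cL$ is unramified along every divisor on $Z_1$. By Lemma \ref{lem:model}(i), it is unramified along every crepant divisor whose centre is not contained in $Y$.

\textsc{Step 3.} Let $R$ be a crepant divisor whose centre $P$ lies in $Y$. As $Y$ contains no stratum, we have $a(R)=1$. By \cite[Corollary 1.4.3]{BCHM10} there is a projective birational morphism $\pi\colon Z^+\to Z_1$ from a $\QQ$-factorial variety whose exceptional locus is $R$. Let $B^+$ be the strict transform of $B_1$. Then $(Z^+,B^+)$ is a Calabi--Yau pair. We have $B^+=\pi^*B_1-cR$ with $c>0$, so $B^+$ is $\pi$-ample.

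The local system $\cM_1$ is also admissible on $B^+$. It therefore extends to a local system $\cM^+$ on a neighbourhood of $B^+\setminus Y^+$, where $Y^+$ has codimension at least four in $Z^+$. We enlarge $Y^+$ so that it contains the closure of $Y\setminus P$. Then $\cM^+$ and $\cL$ have the same germ along $B^+\setminus(Y^+\cup R)$. We cannot conclude directly from this, since $R$ may be tangent to $B^+$. Instead we add an auxiliary ample divisor to the boundary.

Let $V\subset Z_1$ be the intersection of $\dim P$ general very ample divisors, and put $V^+=\pi^{-1}(V)$. Both are normal of dimension at least four, $V\cap P$ is finite and non-empty, and $Y^+\cap V^+$ has codimension at least four in $V^+$. Choose an ample effective divisor $H$ on $V$ which misses $P$. For $m\gg0$, the divisor $D=B^+|_{V^+}+m\pi^*H$ is ample. We define a germ along $D\setminus Y^+$ by gluing
\[
\cL\ \text{ along }D\setminus(Y^+\cup R)\qquad\text{and}\qquad\cM^+\ \text{ along }D\setminus(Y^+\cup\pi^{-1}H).
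\]
By Lemma \ref{lem:germs} for $(V^+,D)$, this germ comes from a local system $\cL'$ on a dense open subset of $U\cap V$. Now $\cL'$ and $\cL$ have the same germ along $H$. By Lemma \ref{lem:germs} for $(V,H)$, they are isomorphic.

Since $B^+$ is $\pi$-ample, the divisor $R\cap V^+$ meets $B^+$. The intersection has codimension two in $V^+$, so it contains a point outside $Y^+$. Near this point $\cL'$ is constant. Since $V^+$ is generically transversal to $R$, the local system $\cL$ is unramified along $R$. Thus $\cL$ is admissible.

\textsc{Step 4.} We return to $Z$. Being admissible, $\cL$ is defined on the smooth locus of $Z$. Let $B^\circ\subset B$ be an open subset, containing the generic points of all strata, on which $\cL|_B$ and $\cM$ are both defined. By Step 2, their pullbacks to $\Theta$ are isomorphic near the generic points of the strata. Since $\Theta$ is snc, the isomorphism extends to $\Theta\cap p^{-1}(B^\circ)$. The proper surjection $\Theta\to B$ has connected fibres \cite[5.48]{KM98}, so the isomorphism descends to $B^\circ$.
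\end{proof}

\begin{corollary}\label{cor:principle}
Suppose that we are given admissible local systems on the strata of all chambers, walls and ridges of $\Sigma$, together with transitive isomorphisms between their restrictions to substrata. Then they are, compatibly, the restrictions of a constant local system on $X_0$.
\end{corollary}

\begin{proof}
We extend the data by induction on the codimension $k\geqslant3$ of a cell $\tau$. The data already constructed form an admissible local system on $\partial Z_\tau$. By Proposition \ref{prop:compact} and Theorem \ref{thm:C}, it extends to $Z_\tau$. In the end we obtain an admissible local system on $X_0$, which is constant by Proposition \ref{prop:trivial}.
\end{proof}

\section{Computing the dual complex}\label{sec:dual}

\subsection{The developing map}

We call a map to $\RR^n$ \emph{convex at a point} if it sends some neighbourhood of the point homeomorphically onto a convex set.

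\begin{proposition}\label{prop:dev}
There is a continuous map $\delta\colon\Sigma\to\RR^n$ which sends each chamber affinely onto a unimodular simplex and satisfies \eqref{eq:wall} at each interior wall. It is convex at the interior points of all chambers, walls and ridges. Moreover, the group $G$ in Corollary \ref{cor:circle} is trivial.
\end{proposition}

\begin{proof}
On the stratum of a chamber or a wall $\tau$, let $\cA$ be the constant local system of integral affine functions on the union of the chambers containing $\tau$. It has rank $n+1$. We must extend $\cA$ to the stratum $Z$ of a ridge $\tau$. If the link is an interval, then $\cA$ is constant on $\partial Z$, and we take the constant extension.

If the link is a circle, we use the fibration $Z\dashrightarrow W$ of Corollary \ref{cor:circle}. A section of $\cA$ on $B_F$ assigns integers to the $n-1$ vertices of $\tau$ and to the components of $B_F$. The condition is that the resulting divisor class on $F$ has degree zero on each component of $B_F$. Since $F$ is toric, these assignments form a lattice of rank $(n-1)+2$. So $\cA$ is constant on $B_F$, and is therefore the pullback of a local system on an open subset of $W$. This local system becomes constant on the Galois cover $A\dashrightarrow W$. By Corollary \ref{cor:circle}, its pullback to $Z$ is admissible.

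By Corollary \ref{cor:principle}, $\cA$ is constant. Hence the affine coordinates of one chamber continue consistently to all chambers. The resulting map $\delta$ is continuous, because the chambers around any cell are connected through interior walls.

Convexity is clear along chambers and walls. For ridges whose link is an interval, it is Lemma \ref{lem:interval}. If the link is a circle, then $\delta$ winds it some number $w\geqslant1$ of times around the origin of $\RR^2$. The fan of $F$ winds once, so $w|G|=1$. Thus $G$ is trivial and $\delta$ is a local homeomorphism along the ridge.
\end{proof}

The next step is a variant of the Tietze--Nakajima theorem.

\begin{proposition}\label{prop:polytope}
The map $\delta$ identifies $\Sigma$ with a regular unimodular triangulation of a convex lattice polytope $\Delta$.
\end{proposition}

\begin{proof}
Give each cell the Euclidean metric induced by $\delta$. We show by induction on $k\geqslant3$ that $\delta$ is convex along the cells of codimension $k$. The link $\Lambda$ of such a cell is a connected spherical complex with a map to $S^{k-1}$. By induction, this map is locally an isometry onto a convex polyhedral set of full dimension. So shortest paths in $\Lambda$ map to arcs of great circles.

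We claim that they have length at most $\pi$. Otherwise, take a subarc of length $\pi$ in the interior of a shortest path. A supporting great sphere at a point of this subarc contains the whole great circle. So a neighbourhood of the subarc is isometric to a neighbourhood of its image in an intersection of hemispheres, each having the great circle in its boundary. Since $k-1\geqslant2$, we can rotate the subarc slightly about its endpoints inside this set. We obtain a path of the same length with a corner, which can be shortened. This proves the claim.

It follows that $\Lambda\to S^{k-1}$ is injective, and that the cone over its image is convex. This completes the induction. Shortest paths in $\Sigma$ now map isometrically to line segments. Hence $\delta$ is injective with convex image.

For regularity, let $L$ be a relatively ample line bundle on $X$. We look for a piecewise affine function $h$ with $\sum h(v_i)(D_i\cdot\Gamma)=L\cdot\Gamma$ at every interior wall. Around an interior ridge, such a function is obtained by writing $L|_F$ as a toric divisor. Local solutions differ by affine functions, and the complement of the $(n-3)$-skeleton in the interior of $\Delta$ is simply connected. So there is a global solution. It is strictly convex across every interior wall, as $L\cdot\Gamma>0$.
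\end{proof}

\subsection{The polytope is a simplex}

For a face $\Phi$ of $\Delta$, let $T_\Phi\subset\CC^n$ be its complexified tangent space. By Lemmas \ref{lem:chamber} and \ref{lem:interior}, the maps $\rho_\tau$ identify $H^{1,0}$ of every minimal stratum with $\CC^n$, compatibly with crossing walls. Restriction to a minimal stratum thus embeds $H^{p,0}(Z_\tau)$ in $\bigwedge^p\CC^n$ for every cell $\tau$. This embedding does not depend on the chosen minimal stratum.

If $\tau$ lies in a facet of $\Delta$, then it is a face of an exterior wall in that facet. So Lemma \ref{lem:exterior}(i) gives
\begin{equation}\label{eq:bound}
H^{p,0}(Z_\tau)\subset\textstyle\bigwedge^pT_{\Phi(\tau)},
\end{equation}
where $\Phi(\tau)$ is the smallest face of $\Delta$ containing $\tau$. Equality holds for chambers and walls.

\begin{proof}[Proof of Theorem \ref{thm:A}]
It remains to show that $\Delta$ has at most $n+1$ facets, and we may assume $n\geqslant2$. Consider the cochain complex
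\[
K^a=\bigoplus_{\dim\tau=a}H^{n-1,0}(Z_\tau),
\]
which resembles Danilov's complex for the toric variety of $\Delta$ \cite[\S12]{Dan78}. Since $X_0$ is Du Bois, $h^{2n-2}(\cO_{X_0})=h^{2n-2}(\cO_{X_t})=1$ for $t\neq0$; see \cite{KK10}. By Lemma \ref{lem:forms}(ii), $H^{n-1}(K^\bullet)$ has dimension at most one.

Orient the chambers as in $\RR^n$, and give the exterior walls the boundary orientation. For $c\in K^{n-1}$ and a facet $\Phi$, put
\[
s_\Phi(c)=\sum_{\tau\subset\Phi}c(\tau)\in\textstyle\bigwedge^{n-1}T_\Phi .
\]
A ridge in the boundary of $\Phi$ lies in two facets, so it contributes nothing to $K^{n-2}$ by \eqref{eq:bound}. By Stokes' formula, $s_\Phi$ vanishes on coboundaries.

Conversely, suppose that we are given $s_\Phi\in\bigwedge^{n-1}T_\Phi$ with $\sum s_\Phi=0$. Choose a cochain on $\partial\Delta$ with these sums. Its total sum is zero, so it extends to a cocycle on the ball $\Delta$ with values in $\bigwedge^{n-1}\CC^n$. This cocycle lies in $K^{n-1}$, since \eqref{eq:bound} is an equality for walls. Hence $H^{n-1}(K^\bullet)$ surjects onto the kernel of
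\[
\bigoplus_\Phi\textstyle\bigwedge^{n-1}T_\Phi\longrightarrow\bigwedge^{n-1}\CC^n .
\]
Each summand is a line and the target has dimension $n$. So there are at most $n+1$ facets.
\end{proof}

\section{The strata of the degenerate fibre}\label{sec:strata}

\subsection{Twisted walls}

We apply Corollary \ref{cor:principle} a second time.

\begin{proposition}\label{prop:twisted}
There are no twisted walls.
\end{proposition}

\begin{proof}
On the stratum $D$ of a twisted wall, let $\cE$ be the pullback of the sign local system of $A^\sharp\to\Alb(D)$. It is not constant, and it has a tautological trivialization over $\partial D$. On the strata of all other walls and chambers we put $\cE=\ZZ$. By Corollary \ref{cor:principle}, it suffices to extend $\cE$ admissibly to the stratum $Z$ of each ridge.

We may assume that the link is an interval, with ends $D_0$ and $D_l$, since otherwise $\cE$ is constant on $\partial Z$. Take a Koll\'ar--Xu model $Z_1\to W$. If $\dim W<n$, the extension exists by Lemma \ref{lem:interval}, Proposition \ref{prop:compact} and Theorem \ref{thm:extension}. So assume that $\dim W=n$, and use the notation of Lemma \ref{lem:toric}.

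Let $D$ be a component of $B_1$, and let $G_D\subset G$ be the stabilizer of a component of $B_F$ lying in $D$. Then $D\dashrightarrow W$ factors through a fibration $D\dashrightarrow A/G_D$ in rational curves. If $G_D$ is trivial, then $H^{n,0}(D)\neq0$. Otherwise $G_D$ is generated by a reflection, $\partial D$ is connected, and $H^{n,0}(D)=0$. Among the components of $\partial Z$, the second case therefore occurs exactly for $D_0$ and $D_l$. So $G$ is dihedral, generated by corresponding reflections $s_0$ and $s_l$.

We claim that, for $i=0,l$, the wall of $D_i$ is twisted if and only if $s_i$ acts freely on $A$. The Albanese morphism of $D_i$ factors through $A/s_i$, so $A/s_i\to\Alb(D_i)$ has connected fibres. In the twisted case, $s_i$ thus exchanges the two elliptic curves in each fibre. Then it acts freely, and $A\to A/s_i$ is the pullback of $A^\sharp\to\Alb(D_i)$. In the other case, the quotient of the elliptic fibre by $s_i$ is dominated by a rational surface, so $s_i$ has fixed points.

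In particular, if $s_0$ and $s_l$ are conjugate, then both walls are twisted or neither is. Hence there is a character $\chi\colon G\to\{\pm1\}$ with $\chi(s_i)=-1$ exactly for the twisted ends. It defines a local system on an open subset of $W$, which we pull back to $Z$. By Lemma \ref{lem:toric}(iii), a nontrivial inertia group of a crepant divisor is generated by a reflection. This reflection has a fixed point on $A$, so $\chi$ is trivial on it. The pullback is therefore admissible. It is isomorphic to $\cE$ on each component of $\partial Z$. As the link is an interval, these isomorphisms can be adjusted by signs so that they agree.
\end{proof}

\subsection{The Albanese morphisms}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The statement on minimal strata follows from Lemma \ref{lem:chamber} and \eqref{eq:link}. Let $Z=Z_\tau$ and $\Phi=\Phi(\tau)$.

We first show that $H^{1,0}(Z)=T_\Phi$, by descending induction on $\dim\tau$. This is known for chambers and walls. For an interior ridge it holds because $G$ is trivial, so that $Z$ is fibred over a minimal stratum. In all other cases $H^{\dim Z-2,0}(Z)=0$. By induction, an element of $T_\Phi$ defines compatible $1$-forms on all strata of $\partial Z$. By Lemma \ref{lem:forms}(ii), their conjugates come from a class in $H^1(\partial Z,\cO)$. By Lemma \ref{lem:forms}(iv), this class lifts to $H^1(Z,\cO)$. Together with \eqref{eq:bound}, this proves the equality.

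Let $A\subset Z$ be a minimal stratum. Then $\Alb(Z)$ is a quotient of $A$ of dimension $d=\dim\Phi$, and so is isogenous to $E^d$.

Let $Z\dashrightarrow W$ be the MRC fibration. It remains to show that $W\dashrightarrow\Alb(Z)$ is birational. All substrata of $Z$ dominate $W$, so their covering families of rational curves are contracted. In particular, the isomorphisms \eqref{eq:link} between the minimal strata of $Z$ commute with the maps to $W$.

For each facet $\Psi\supset\Phi$, choose an exterior wall in $\Psi$ containing $\tau$. By Proposition \ref{prop:twisted}, the general Albanese fibres of its stratum are rational surfaces, and they are contracted in $W$. Thus $A\dashrightarrow W$ is invariant under translation by the elliptic curve $E_\Psi\subset A$ on which the forms in $T_\Psi$ vanish. We obtain dominant maps
\[
A\Big/\sum_{\Psi\supset\Phi}E_\Psi\ \dashrightarrow\ W\ \dashrightarrow\ \Alb(Z).
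\]
The composition is an isogeny, since both ends have $\bigcap T_\Psi=T_\Phi$ as their space of $1$-forms. By Galois theory, $W$ is birational to an intermediate abelian variety. By the universal property, this must be $\Alb(Z)$.
\end{proof}

\section{Comparison to Hilbert schemes}\label{sec:hilb}

Let $Y\to C$ be a projective Kulikov model of K3 surfaces of type II, with chain of components $Y_0,\dots,Y_m$. The degeneration $I^n_{Y/C}$ of \cite{GHHZ21} is a minimal dlt degeneration in our sense. Its dual complex is the $n$-th symmetric product of the subdivided interval $[0,m]$. This is the lattice simplex
\[
0\leqslant x_1\leqslant\dots\leqslant x_n\leqslant m,
\]
triangulated by the hyperplanes $x_i\in\ZZ$ and $x_i-x_j\in\ZZ$.

Consider a lattice point at which the value $v$ occurs $b_v$ times. The corresponding component is birational to $\prod_v\mathrm{Hilb}^{b_v}(Y_v)$. The two end factors are rational. Every other factor with $b_v>0$ is fibred in rationally connected varieties over the elliptic double curve. The irregularity of the component is therefore the number of distinct coordinates strictly between $0$ and $m$. This is the dimension of the smallest face containing the lattice point, in agreement with Theorem \ref{thm:B}. The $n+1$ rationally connected components arise from the $n+1$ ways of distributing $n$ points between the two ends of the chain.

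\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BM19]{BM19} M.~Brown, E.~Mazzon, \emph{The essential skeleton of a product of degenerations}, Compos. Math. 155 (2019).

\bibitem[Dan78]{Dan78} V.~Danilov, \emph{The geometry of toric varieties}, Russian Math. Surveys 33 (1978).

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Fri15]{Fri15} R.~Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

\bibitem[Fuj11]{Fuj11} O.~Fujino, \emph{Semi-stable minimal model program for varieties with trivial canonical divisor}, Proc. Japan Acad. Ser. A 87 (2011).

\bibitem[GHHZ21]{GHHZ21} M.~Gulbrandsen, L.~Halle, K.~Hulek, Z.~Zhang, \emph{The geometry of degenerations of Hilbert schemes of points}, J. Algebraic Geom. 30 (2021).

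\bibitem[GHK15]{GHK15} M.~Gross, P.~Hacking, S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

\bibitem[GKK10]{GKK10} D.~Greb, S.~Kebekus, S.~Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. 146 (2010).

\bibitem[GKKP11]{GKKP11} D.~Greb, S.~Kebekus, S.~Kov\'acs, T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

\bibitem[GM88]{GM88} M.~Goresky, R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[Har20]{Har20} A.~Harder, \emph{Mixed Hodge structures in log symplectic geometry}, arXiv:2005.11367.

\bibitem[HHZ26]{HHZ26} L.~Halle, K.~Hulek, Z.~Zhang, \emph{Degenerations of generalized Kummer varieties}, arXiv:2604.14890.

\bibitem[HM07]{HM07} C.~Hacon, J.~McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. 138 (2007).

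\bibitem[Kaw81]{Kaw81} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem[KH26]{KH26} P.~Kennedy-Hunt, \emph{The logarithmic generalised Kummer locus and its tropicalisation}, arXiv:2610.08935.

\bibitem[KK10]{KK10} J.~Koll\'ar, S.~Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. 23 (2010).

\bibitem[KKMS73]{KKMS73} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KLSV18]{KLSV18} J.~Koll\'ar, R.~Laza, G.~Sacc\`a, C.~Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier 68 (2018).

\bibitem[KM98]{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

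\bibitem[Kul77]{Kul77} V.~Kulikov, \emph{Degenerations of K3 surfaces and Enriques surfaces}, Math. USSR-Izv. 11 (1977).

\bibitem[KX16]{KX16} J.~Koll\'ar, C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. 205 (2016).

\bibitem[Nag08]{Nag08} Y.~Nagai, \emph{On monodromies of a degeneration of irreducible symplectic K\"ahler manifolds}, Math. Z. 258 (2008).

\bibitem[NX16]{NX16} J.~Nicaise, C.~Xu, \emph{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).

\bibitem[NXY19]{NXY19} J.~Nicaise, C.~Xu, T.~Y.~Yu, \emph{The non-archimedean SYZ fibration}, Compos. Math. 155 (2019).

\bibitem[PP81]{PP81} U.~Persson, H.~Pinkham, \emph{Degeneration of surfaces with trivial canonical bundle}, Ann. of Math. 113 (1981).

\bibitem[ST25]{ST25} Q.~Shafi, C.~Tschanz, \emph{From logarithmic Hilbert schemes to degenerations of hyperk\"ahler varieties}, arXiv:2512.21190.

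\bibitem[Ste76]{Ste76} J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[Ver96]{Ver96} M.~Verbitsky, \emph{Cohomology of compact hyper-K\"ahler manifolds and its applications}, Geom. Funct. Anal. 6 (1996).

\end{thebibliography}

\end{document}
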